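\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks = true, citecolor = black]{hyperref}

\title[Invisibility of self-similar sets]{On the invisibility of one-dimensional self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\vis}{\mathrm{Vis}}
\newcommand{\Fav}{\operatorname{Fav}}
\newcommand{\dist}{\operatorname{dist}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
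\newtheorem{remark}[equation]{Remark}

\begin{document}

\begin{abstract} I prove that the $n$-th generation of the four-corner Cantor set has Favard length $O((\log n)^{C}/n)$. The power of $n$ is sharp. The same bound holds for every homogeneous self-similar $1$-set in the plane which is not contained in a line. \end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K \subset \R^{2}$ be compact, and let $\theta \in S^{1}$. The \emph{visible part} $\vis_{\theta}(K)$ consists of those $x \in K$ for which the ray $\{x + t\theta : t > 0\}$ avoids $K$. Orponen \cite{Or1} showed that $\vis_{\theta}(K)$ has Hausdorff dimension at most $1.99$ for almost every $\theta$. The optimal constant is now known to be $\tfrac{3}{2}$, by the upper bound of Orponen and Rutar \cite{OR} and the example of Orponen \cite{Or2}; see \cite{HJL} for higher dimensions.

These results have content for sets of dimension larger than one. At the critical dimension one, the question is how much of the set can be seen at a given resolution. This is a second visibility problem recalled in the introduction of \cite{Or1}: to quantify the invisibility of purely $1$-unrectifiable sets. In this paper, I find the sharp exponent in that problem for homogeneous self-similar sets.

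Write $\pi_{\theta}(x) := x \cdot \theta$. Then $\pi_{\theta}(K)$ is the shadow cast by $K$, or equally by its visible part, when the light travels perpendicularly to $\theta$. The \emph{Favard length} of $K$ is the average size of the shadow,
\begin{displaymath} \Fav(K) := \int_{S^{1}} |\pi_{\theta}(K)| \, d\sigma(\theta), \end{displaymath}
where $\sigma$ is normalised arc length and $|\cdot|$ is Lebesgue measure. If $K$ is purely unrectifiable and has finite length, then $\Fav(K) = 0$ by Besicovitch's theorem \cite{Be}. Hence $\Fav(K(\delta)) \to 0$ as $\delta \to 0$, where $K(\delta)$ is the closed $\delta$-neighbourhood of $K$. \emph{Buffon's needle problem} asks for the rate.

The model case is the four-corner Cantor set $\bigcap K_{n}$. Here $K_{0} = [0,1]^{2}$, and $K_{n + 1}$ is formed by replacing each square of $K_{n}$ with the four squares of one quarter the side-length in its corners. The main earlier results are the following.
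\begin{itemize}
\item Mattila \cite{Mat} proved that $\Fav(K_{n}) \gtrsim 1/n$, and Bateman and Volberg \cite{BaV} improved this to $(\log n)/n$.
\item Peres and Solomyak \cite{PS} gave the first explicit upper bound. They also showed that the expected Favard length of a random analogue of $K_{n}$ has order $1/n$.
\item Nazarov, Peres, and Volberg \cite{NPV} proved that $\Fav(K_{n}) \lesssim_{\varepsilon} n^{-1/6 + \varepsilon}$. Their method has been refined, and has produced power laws for further self-similar sets \cite{LZ,BV1,BLV,LM,Mar}.
\item For general self-similar sets of dimension one with equal contraction ratios and no rotations, Bond and Volberg \cite{BV2} obtained the bound $\exp(-c\sqrt{\log n})$.
\end{itemize}
See \cite{LMT} for a recent account, including nonlinear projections. To my knowledge, the exponents in the available power laws are all far from the value $1$ suggested by the lower bounds.

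Recall that contractions $T_{d}$, $d \in D$, satisfy the \emph{open set condition} if there is a non-empty bounded open set $U$ such that the sets $T_{d}(U)$ are disjoint subsets of $U$. Their \emph{attractor} is the non-empty compact set $K$ with $K = \bigcup_{d} T_{d}(K)$.

\begin{thm}\label{main} Let $L \geq 2$, let $D \subset \R^{2}$ be a set of $L$ points, and let $O$ be an orthogonal matrix. Assume that the maps $T_{d}(x) = L^{-1}O(x + d)$, $d \in D$, satisfy the open set condition, and that their attractor $K$ is not contained in a line. Then there is a constant $C \geq 1$ such that
\begin{equation}\label{mainBound} \frac{1}{Cn} \leq \Fav(K(L^{-n})) \leq \frac{C(\log n)^{C}}{n}, \qquad n \geq 3. \end{equation}
Moreover, $|\pi_{\theta}(K(L^{-n}))| = n^{-1 + o(1)}$ as $n \to \infty$, for almost every $\theta \in S^{1}$. \end{thm}

The lower bound in \eqref{mainBound} is Mattila's; the new part is the upper bound. For the four-corner set, the theorem and \cite{BaV} give
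\begin{displaymath} \frac{\log n}{n} \lesssim \Fav(K_{n}) \lesssim \frac{(\log n)^{C}}{n}. \end{displaymath}
If $\theta$ is not parallel to a coordinate axis, the length of $\vis_{\theta}(K_{n})$ is comparable to the length of its shadow, with constants depending on $\theta$. So, from almost every direction, the visible part of $K_{n}$ has length $n^{-1 + o(1)}$.

\begin{remark} No arithmetic assumptions on $D$ or $O$ are needed. The power of $\log n$ produced by the proof depends on the system and is large. In particular, I do not determine whether $\Fav(K_{n}) \sim (\log n)/n$. The assumption that the maps $T_{d}$ share their linear part is used in an essential way, through the product formula \eqref{product}. \end{remark}

\subsection{A few words on the method}

Fix a line, and count the pieces of $K$ of generation $j$ which lie on it. As $j$ grows, this number resembles a critical branching process. If the variance per generation is $\lambda$, then after $n$ generations the surviving lines should meet about $n\lambda$ pieces each, and the shadow should have length about $1/(n\lambda)$. The use of such ``stacks'' of pieces goes back to \cite{PS,NPV}. To make the picture rigorous, three things need to be shown.

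\emph{The variance is rarely small.} Up to logarithms, we need $\lamb\lambda \geq 1/N$ outside a set of directions of measure $1/N$. As in \cite{NPV}, I split the Fourier transform of the natural measure into a rapidly oscillating product, viewed as the density of a measure $\rho$, and a slowly oscillating product $Q$. The danger is that $\rho$ lives where $Q$ is small. Instead of removing that set, I estimate $\int \log |Q| \, d\rho$. If $\rho$ were a Poisson measure, Jensen's inequality would give exactly the right lower bound. And since $\log |Q|$ is a \emph{sum}, the integral essentially depends on only polylogarithmically many Fourier coefficients of $\rho$. The deviations of these coefficients are counts of near-coincidences, and have mean about $1/N$.

\emph{Distant pieces are uncorrelated.} The correlation of two pieces is a projection of their difference measure, which has dimension larger than one. So its high-frequency part is small, much as in the treatment of ``bad lines'' in \cite{Or1}. It matters that the correlations are small in absolute value: we may then discard any collection of pieces, however it depends on the direction.

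\emph{The variance does not come from rare, very tall stacks.} For this I freeze every piece as soon as it belongs to a tall stack, and test the resulting function against a kernel which undoes the factor $Q$. The kernel is a relative of the whitening filter in the prediction theory of Szeg\H{o} and Kolmogorov, where the mean of a logarithm plays the same role as above.

These three steps are carried out in Sections \ref{s:single}--\ref{s:crowded}.

\section{Proof of the main result}

If $D$ lies on a line, then $O$ does not preserve the direction of that line, since otherwise $K$ would lie on a line. In that case the digit set $D + LO^{-1}D$ of the second iterate of the system is not collinear. So, after iterating and dilating, we may assume that $D$ is not collinear and $D \subset B(0,1)$. All discs are closed. The constants in the notations $\lesssim$ and $O(1)$ depend only on the system.

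Write $A := L^{-1}O$. For a word $w \in D^{j}$, let $|w| := j$ and $z_{w} := \sum_{k \leq j} A^{k}w_{k}$. Let $\mu$ be the law of $\sum_{k \geq 1} A^{k}d_{k}$, where the $d_{k}$ are independent and uniform in $D$. Let $\mu_{w}$ be $L^{-|w|}$ times the image of $\mu$ under $x \mapsto z_{w} + A^{|w|}x$. Then $\mu = \sum_{w \in D^{j}} \mu_{w}$. The support of $\mu_{w}$, and the points $z_{v}$ for all extensions $v$ of $w$, lie in $B(z_{w},L^{-|w|})$.

We use the convention $\hat{\nu}(\xi) = \int e^{-2\pi i x \cdot \xi} \, d\nu(x)$. For $k \in \Z$ and $j \geq 0$, put
\begin{displaymath} P_{k}(\xi) := \frac{1}{L}\sum_{d \in D} e^{-2\pi i A^{k}d \cdot \xi} \quad \text{and} \quad Y_{j} := \{A^{-j}z_{w} : w \in D^{j}\} \subset B(0,L^{j}). \end{displaymath}
Then
\begin{equation}\label{product} \hat{\mu} = \prod_{k \geq 1} P_{k} \quad \text{and} \quad H_{j}(\xi) := L^{-j}\sum_{y \in Y_{j}} e^{-2\pi i y \cdot \xi} = \prod_{k = 1 - j}^{0} P_{k}(\xi). \end{equation}
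Here we used that $Y_{j}$ has $L^{j}$ distinct points. In fact, the sets $z_{w} + A^{j}U$, $w \in D^{j}$, are disjoint by the open set condition, so $Y_{j}$ is $a$-separated for some $a \in (0,1)$ independent of $j$. For $g \leq j$, the set $Y_{j}$ is a union of $L^{j - g}$ disjoint translates of $Y_{g}$, by $aL^{g}$-separated vectors. Hence a disc of radius $s \geq 1$ contains $\lesssim s$ points of $Y_{j}$. Summing over dyadic annuli, we find for $j \geq 1$, $x \in \R^{2}$, and $X \geq 1$ that
\begin{equation}\label{sums} \sum_{y \in Y_{j}} \min\{X,|y - x|^{-1}\} \lesssim X + j \quad \text{and} \quad \sum_{y \neq y' \in Y_{j}} |y - y'|^{-1} \lesssim jL^{j}. \end{equation}
We will often use the bound $\sigma\{\theta : |x \cdot \theta| \leq s\} \lesssim s/|x|$. We also need the mean value inequality: if $B$ is a ball of radius $T$ in $\R^{q}$, $q \in \{1,2\}$, and $(x_{l})$ is a finite sequence in $\R^{q}$, then
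\begin{equation}\label{meanValue} \int_{B} \Big| \sum_{l} e^{-2\pi i x_{l} \cdot \xi} \Big|^{2} \, d\xi \lesssim T^{q} \cdot \#\{(l,l') : |x_{l} - x_{l'}| \leq 1/T\}. \end{equation}
(Majorise $\mathbf{1}_{B}$ by a function with Fourier support in $B(0,1/T)$, and expand the square.) The next lemma is proved in Appendix \ref{s:appendix}.

\begin{lemma}\label{aux} After decreasing $a$, there are $\eta,c \in (0,\tfrac{1}{4}]$ such that the following hold for all $j \geq 1$.
\begin{itemize}
\item[(i)] There are $\lesssim L^{(1 - a)j}$ pairs $w,w' \in D^{j}$ with $w_{1} \neq w_{1}'$ and $|z_{w} - z_{w'}| \leq 3L^{-j}$.
\item[(ii)] $\int_{B} |H_{j}|^{4} \lesssim L^{-(1 + 2\eta)j}$ for every disc $B$ of radius $1$.
\item[(iii)] If $k \geq 1$, $L^{-j} \leq \lambda \leq 1$, and $B$ is a disc of radius $L^{k}$, then
\begin{displaymath} \int_{B \cap \{|P_{k}| \leq \lambda\}} L^{j}|H_{j}(\xi)|^{2} \, d\xi \lesssim \lambda^{c}|B|. \end{displaymath}
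\end{itemize}
\end{lemma}

\subsection{The energy of a single piece}\label{s:single}

\begin{proposition}\label{single} There is a constant $C_{1} \geq 4$ with the following property. Let $R$ be a large integer, and let $N$ be a power of $L$ with $R^{C_{1}} \leq N \leq L^{R}$. Then there is a Borel set $E \subset S^{1}$ with $\sigma(E) \leq R^{C_{1}}/N$ such that every $\theta \in S^{1} \setminus E$ satisfies
\begin{equation}\label{coincidences} \#\{(y,y') \in Y_{R} \times Y_{R} : |(y - y') \cdot \theta| \leq R^{3}/N\} \leq 2L^{R} \end{equation}
and
\begin{equation}\label{goodMass} \int_{G_{\theta}} L^{R}|H_{R}(t\theta)|^{2} \, dt \gtrsim \frac{N}{R}. \end{equation}
Here $G_{\theta}$ is the set of those $t \in \R$ for which
\begin{displaymath} \frac{N}{R^{3}} \leq |t| \leq NR^{3}, \qquad \min_{1 \leq k \leq 3R} |P_{k}(t\theta)| \geq R^{-C_{1}}, \qquad \prod_{k = 1}^{3R} |P_{k}(t\theta)| \geq \frac{R^{-C_{1}}}{N}. \end{displaymath}
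\end{proposition}

\begin{proof} The exponents in the expressions $R^{O(1)}$ below do not depend on $C_{1}$, which is chosen at the end to exceed all of them. By \eqref{sums}, the number of pairs $y \neq y'$ counted in \eqref{coincidences} has $\sigma$-mean $\lesssim L^{R}R^{4}/N$. So \eqref{coincidences} holds outside a set of measure $\lesssim R^{4}/N$.

\emph{Step 1: trigonometric approximation.} Let $\tau$ be a fixed negative power of $R$, so small that $\tau^{c} \leq R^{-5}$ and $\tau^{1/(L - 1)} \leq R^{-5}$. For $s \in [0,1]$, set
\begin{displaymath} \phi_{0}(s) := -\log \max\{s,\tau\} \quad \text{and} \quad \phi_{1}(s) := \max\{0,\min\{1,2 - s/\tau\}\}. \end{displaymath}
If $\phi \in \{\phi_{0},\phi_{1}\}$, then $\phi(|P_{k}(\xi)|)$ is a function of the point $(A^{k}d \cdot \xi)_{d \in D}$ on the torus $(\R/\Z)^{L}$. This function does not depend on $k$, and its supremum and Lipschitz constant are $\lesssim 1/\tau$. Replacing it by a Fej\'er mean of a suitable order $\Lambda = R^{O(1)}$, we obtain
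\begin{equation}\label{fejer} \phi(|P_{k}(\xi)|) = \sum_{\zeta \in \calZ_{k}} c_{\zeta}e^{-2\pi i \zeta \cdot \xi} + O(R^{-5}), \qquad \xi \in \R^{2}, \end{equation}
where $\calZ_{k} := \{A^{k}\sum_{d} m_{d}d : m_{d} \in \Z, \, |m_{d}| \leq \Lambda\}$. Both $\# \calZ_{k}$ and $\sum |c_{\zeta}|$ are at most $R^{O(1)}$. Let $b$ be the least integer with $\Lambda L^{1 - b} \leq a/2$, and put $X := L^{b}$. Then $b \lesssim \log R$ and $X \leq R^{O(1)} \leq N$. Note that $|\zeta| \leq a/2$ for all $\zeta \in \calZ_{k}$ with $k > b$.

\emph{Step 2: comparison of measures.} For $\theta \in S^{1}$, let $\omega$ be the Poisson measure
\begin{displaymath} \frac{1}{\pi} \cdot \frac{N \, dt}{N^{2} + t^{2}} \end{displaymath}
on the line $\{t\theta : t \in \R\}$. Let $\omega'$ be the product of $\omega$ and the Poisson measure with parameter $X$ on the perpendicular line. These are probability measures on $\R^{2}$, with
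\begin{displaymath} \hat{\omega}(x) = e^{-2\pi N|x \cdot \theta|} \quad \text{and} \quad \widehat{\omega'}(x) = e^{-2\pi N|x \cdot \theta| - 2\pi X|x \cdot \theta^{\perp}|}. \end{displaymath}
Define $\rho := L^{R}|H_{R}|^{2}\omega$ and $\rho' := L^{R}|H_{R}|^{2}\omega'$. Then
\begin{displaymath} \hat{\rho}(\zeta) = L^{-R}\sum_{y,y' \in Y_{R}} \hat{\omega}(\zeta + y - y'), \end{displaymath}
and similarly for $\rho'$. We have $\int \hat{\omega}(x) \, d\sigma(\theta) \lesssim 1/(N|x|)$. If $|\zeta| \leq a/2$, then $|\zeta + y - y'| \geq |y - y'|/2$ for $y \neq y'$, so \eqref{sums} gives
\begin{displaymath} \int |\hat{\rho}(\zeta) - \hat{\omega}(\zeta)| \, d\sigma(\theta) \lesssim \frac{R}{N}. \end{displaymath}
For arbitrary $\zeta \in \R^{2}$, we use $0 \leq \hat{\omega}(x) - \widehat{\omega'}(x) \lesssim \min\{1,X|x|\}\hat{\omega}(x)$ and \eqref{sums} to get
\begin{displaymath} \int |\hat{\rho}(\zeta) - \widehat{\rho'}(\zeta)| \, d\sigma(\theta) \lesssim \frac{X + R}{N}. \end{displaymath}
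Apply Chebyshev's inequality to these bounds for each of the $R^{O(1)}$ frequencies in $\calZ_{1} \cup \ldots \cup \calZ_{3R}$, and recall \eqref{fejer}. We find a set $E$ with $\sigma(E) \leq R^{O(1)}/N$ such that, for $\theta \notin E$, we have \eqref{coincidences}, the total masses satisfy $\|\rho'\| \leq \|\rho\| \leq 2$, and
\begin{equation}\label{transfer} \int \phi(|P_{k}|) \, d\rho = O(R^{-5}) + \begin{cases} \int \phi(|P_{k}|) \, d\rho', & 1 \leq k \leq b, \\ \int \phi(|P_{k}|) \, d\omega, & b < k \leq 3R, \end{cases} \end{equation}
for $\phi \in \{\phi_{0},\phi_{1}\}$. Also $\|\rho\| = \hat{\rho}(0) \geq 1$. Fix $\theta \notin E$.

\emph{Step 3: individual factors.} Let $k \leq b$. The density of $\omega'$ is comparable to a constant on each disc of radius $L^{k} \leq X \leq N$. So Lemma \ref{aux}(iii) gives $\rho'\{|P_{k}| \leq \lambda\} \lesssim \lambda^{c}$ for $\tau \leq \lambda \leq 1$. Consequently,
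\begin{equation}\label{smallk} \int \phi_{0}(|P_{k}|) \, d\rho' \lesssim 1 \quad \text{and} \quad \int \phi_{1}(|P_{k}|) \, d\rho' \lesssim R^{-5}, \qquad k \leq b. \end{equation}
For $k > b$, we use the Tur\'an--Nazarov inequality \cite{Na}: if $q$ is a linear combination of $L$ exponentials with real frequencies, $I$ is an interval, and $F \subset I$ has positive measure, then $\sup_{I} |q| \leq (C|I|/|F|)^{L - 1}\sup_{F} |q|$ with $C$ absolute. Since $P_{k}(0) = 1$, the set $\{t : |P_{k}(t\theta)| \leq 2\tau\}$ occupies a proportion $\lesssim \tau^{1/(L - 1)}$ of every interval centred at $0$. The Poisson measure is an average of uniform measures on such intervals, so $\int \phi_{1}(|P_{k}|) \, d\omega \lesssim R^{-5}$. With \eqref{transfer} and \eqref{smallk}, this shows that
\begin{equation}\label{noSmallFactor} \rho\Big\{\min_{1 \leq k \leq 3R} |P_{k}| \leq \tau\Big\} \lesssim R^{-4}. \end{equation}

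\emph{Step 4: Jensen's inequality.} Let $x_{0} := \max\{z_{w} \cdot \theta : w \in D^{3R}\}$, and consider
\begin{displaymath} Q(t) := L^{-3R}\sum_{w \in D^{3R}} e^{2\pi i t(x_{0} - z_{w} \cdot \theta)}. \end{displaymath}
This function is bounded and holomorphic in the upper half-plane, and $|Q(t)| = \prod_{k = 1}^{3R} |P_{k}(t\theta)|$ for $t \in \R$. A proportion $1/N$ of the words $w \in D^{3R}$ share their first $\log_{L} N$ letters with a given maximiser, and these words satisfy $x_{0} - z_{w} \cdot \theta \leq 2/N$. All the terms of $Q(iN)$ are positive, so $Q(iN) \geq e^{-4\pi}/N$. By Jensen's inequality in the half-plane (see \cite[Chapter II]{Ga}),
\begin{displaymath} \sum_{k = 1}^{3R} \int \phi_{0}(|P_{k}|) \, d\omega \leq -\frac{1}{\pi}\int_{\R} \log |Q(t)| \, \frac{N \, dt}{N^{2} + t^{2}} \leq -\log Q(iN) \leq \log N + 4\pi. \end{displaymath}
Put $W := \sum_{k = 1}^{3R} \phi_{0}(|P_{k}|)$, and note that each term is non-negative. By the last estimate, \eqref{transfer}, and \eqref{smallk}, we have $\int W \, d\rho \leq W_{0}$, where $W_{0} := \log N + O(\log R) \lesssim R$. Hence
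\begin{equation}\label{markov} \rho\{W \leq W_{0} + 1\} \geq 1 - \frac{W_{0}}{W_{0} + 1} \gtrsim \frac{1}{R}. \end{equation}

\emph{Step 5: conclusion.} By \eqref{meanValue} and \eqref{coincidences},
\begin{displaymath} \int_{|t| \leq T} L^{R}|H_{R}(t\theta)|^{2} \, dt \lesssim T, \qquad T \geq N/R^{3}. \end{displaymath}
It follows that $\rho\{|\xi| < N/R^{3}\} \lesssim R^{-3}$ and, summing over dyadic ranges, that $\rho\{|\xi| > NR^{3}\} \lesssim R^{-3}$. Remove these two sets, and the set in \eqref{noSmallFactor}, from the set in \eqref{markov}. The remainder has $\rho$-measure $\gtrsim 1/R$. On it, all the factors satisfy $|P_{k}| > \tau$, and their product is $e^{-W} \geq R^{-O(1)}/N$. So the remainder is contained in $\{t\theta : t \in G_{\theta}\}$, if $C_{1}$ is large enough. Since the Poisson density is at most $1/N$, we obtain \eqref{goodMass}. \end{proof}

\subsection{Distinct pieces do not interact}\label{s:cross}

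From now on, $n$ is large and
\begin{displaymath} R := \lceil C_{0}\log n \rceil, \end{displaymath}
where $C_{0} \geq 10$ will be fixed in Lemma \ref{cross}. The exponents in the expressions $R^{O(1)}$ and $n^{O(1)}$ will not depend on $C_{0}$. Let $N$ be a power of $L$ with $R^{C_{1}} \leq N \leq n$, and let $E$ be the set given by Proposition \ref{single}. Note that $N/R^{3} > 2$ and $2NR^{3} \leq \min\{n^{2},L^{R}\}$.

We first build the filter. Put $\epsilon := R^{-C_{1}}/N$, and define on $\R^{2}$
\begin{displaymath} p := \prod_{k = 1}^{3R} \big(|P_{k}|^{2} + R^{-2C_{1} - 2}\big)^{1/2} \quad \text{and} \quad \beta := \frac{\epsilon \hat{\mu}}{p^{2} + \epsilon^{2}} = \frac{\hat{\mu}}{p} \cdot \frac{1}{2\cosh \log (p/\epsilon)}. \end{displaymath}
The function $\hat{\mu}/p$ is the product of $\prod_{k > 3R} P_{k}$, which is a rotated dilate of $\hat{\mu}$, and the $3R$ functions $P_{k}(|P_{k}|^{2} + R^{-2C_{1} - 2})^{-1/2}$. Each of these is bounded by $1$, and has first and second derivatives bounded by $R^{O(1)}$. The first and second derivatives of $\log p$ are also bounded by $R^{O(1)}$. Therefore $|\beta| \leq 1$, and the first and second derivatives of $\beta$ are bounded by $R^{O(1)}$.

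Let $\chi \colon \R \to [0,1]$ be a smooth even function, with first and second derivatives $\lesssim 1$, which equals $1$ for $N/R^{3} \leq |t| \leq NR^{3}$ and is supported in $\{N/(2R^{3}) \leq |t| \leq 2NR^{3}\}$. For $\theta \in S^{1}$, define functions $\kappa_{\theta}$ and $\Phi_{\theta}$ on $\R$ by
\begin{displaymath} \widehat{\kappa_{\theta}}(t) := \chi(t)\beta(t\theta) \quad \text{and} \quad \Phi_{\theta}(t) := \overline{\widehat{\kappa_{\theta}}(t)}\hat{\mu}(t\theta) = \chi(t)\frac{\epsilon |\hat{\mu}(t\theta)|^{2}}{p(t\theta)^{2} + \epsilon^{2}}. \end{displaymath}
The function $\kappa_{\theta}$ is real, since $\beta(-\xi) = \overline{\beta(\xi)}$. Since $|\hat{\mu}| \leq p$,
\begin{equation}\label{filter} 0 \leq \Phi_{\theta} \leq \epsilon \quad \text{and} \quad |\widehat{\kappa_{\theta}}|^{2} \leq \Phi_{\theta}/\epsilon. \end{equation}
Integrating by parts twice,
\begin{equation}\label{decay} |\kappa_{\theta}(x)| + |\widehat{\Phi_{\theta}}(x)| \leq R^{O(1)}N(1 + |x|)^{-2}. \end{equation}
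If $t \in G_{\theta}$, then at the point $t\theta$ we have
\begin{displaymath} \epsilon^{2} \leq p^{2} \leq (1 + R^{-2})^{3R}\prod_{k = 1}^{3R} |P_{k}|^{2} \quad \text{and} \quad \Big| \prod_{k > 3R} P_{k} \Big| \geq 1 - 2\pi L^{-3R}|t| \geq \tfrac{1}{2}. \end{displaymath}
Hence $p^{2} \leq 8|\hat{\mu}|^{2}$ there, and $\Phi_{\theta}(t) \geq \epsilon/16$. So \eqref{goodMass} yields
\begin{equation}\label{diagonal} \int_{\R} \Phi_{\theta}(t)L^{R}|H_{R}(t\theta)|^{2} \, dt \gtrsim R^{-C_{1} - 1}, \qquad \theta \notin E. \end{equation}

For a given direction $\theta$, write $x_{w} := z_{w} \cdot \theta$ and $\theta_{j} := O^{-j}\theta$. For $\calW,\calW' \subset D^{j}$, define
\begin{displaymath} S_{\calW}(t) := \sum_{w \in \calW} e^{-2\pi i tL^{j}x_{w}} \quad \text{and} \quad \langle \calW,\calW' \rangle_{j} := L^{-j}\int_{\R} \Phi_{\theta_{j}}S_{\calW}\overline{S_{\calW'}} \, dt, \end{displaymath}
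and let $\|\calW\|_{j}^{2} := \langle \calW,\calW \rangle_{j}$. If $u \in D^{j - g}$, let $[u] \subset D^{j}$ be the set of its extensions. Then
\begin{equation}\label{cylinder} S_{[u]}(t) = e^{-2\pi i tL^{j}x_{u}}L^{g}H_{g}(t\theta_{j}). \end{equation}
For $j \geq R$, we measure the total interaction between different pieces by
\begin{displaymath} \calX_{j}(\theta) := \sum_{u \neq u' \in D^{j - R}} |\langle [u],[u'] \rangle_{j}|. \end{displaymath}

\begin{lemma}\label{cross} If $C_{0}$ is large enough, then $\sum_{j = R}^{n} \calX_{j}(\theta) \leq 1$ outside a set of directions of measure at most $1/n$. \end{lemma}

\begin{proof} Let $g := \lfloor aR/9 \rfloor$, and put
\begin{displaymath} \Psi_{\theta}(x) := \int_{\R} \Phi_{\theta}(t)L^{g}|H_{g}(t\theta)|^{2}e^{-2\pi i tx} \, dt = L^{-g}\sum_{y,y' \in Y_{g}} \widehat{\Phi_{\theta}}(x + (y - y') \cdot \theta). \end{displaymath}
Fix $R \leq j \leq n$. Splitting the words $u,u'$ into their extensions of length $j - g$ and using \eqref{cylinder}, we get
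\begin{equation}\label{splitCross} \calX_{j}(\theta) \leq L^{g - j}\sum_{v,v'} |\Psi_{\theta_{j}}(y_{v,v'} \cdot \theta_{j})|, \qquad y_{v,v'} := A^{-j}(z_{v} - z_{v'}). \end{equation}
The sum runs over the pairs $v,v' \in D^{j - g}$ which differ somewhere in their first $j - R$ letters.

We record some properties of $\Psi_{\theta}$. By \eqref{decay},
\begin{equation}\label{psiSize} \|\Psi_{\theta}\|_{\infty} \leq n^{O(1)}L^{g}, \quad \text{and} \quad |\Psi_{\theta}(x)| \leq n^{O(1)}L^{g}x^{-2} \text{ for } |x| \geq 4L^{g}. \end{equation}
Since $|\nabla H_{g}| \lesssim L^{g}$ and $|\nabla \beta| \leq R^{O(1)}$, we also have
\begin{equation}\label{psiLip} \|\Psi_{\theta} - \Psi_{\theta'}\|_{\infty} \leq n^{O(1)}L^{2g}|\theta - \theta'|. \end{equation}
Let $\Gamma$ be the set of directions $\theta$ with
\begin{displaymath} \int_{1 \leq |t| \leq n^{2}} |H_{g}(t\theta)|^{4} \, dt \leq L^{-(1 + \eta)g}. \end{displaymath}
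By Lemma \ref{aux}(ii) and polar coordinates, $\sigma(S^{1} \setminus \Gamma) \lesssim n^{4}L^{-\eta g}$. By Cauchy--Schwarz and Plancherel,
\begin{equation}\label{psiL1} \int_{|x| \leq 4L^{g}} |\Psi_{\theta}(x)| \, dx \lesssim L^{g/2}\|\Psi_{\theta}\|_{2} \leq L^{g - \eta g/2}, \qquad \theta \in \Gamma. \end{equation}

\emph{Distant pairs.} Let $y \in \R^{2}$ with $|y| \geq L^{4g}$. We claim that
\begin{equation}\label{onePair} \int_{\Gamma} |\Psi_{\theta}(y \cdot \theta)| \, d\sigma(\theta) \leq \frac{n^{O(1)}L^{g - \eta g/2}}{|y|}. \end{equation}
The directions with $|y \cdot \theta| \geq 4L^{g}$ contribute at most $n^{O(1)}/|y|$, by \eqref{psiSize}. The remaining directions form two arcs of length $\lesssim L^{g}/|y|$, on which $\theta \mapsto y \cdot \theta$ has derivative comparable to $|y|$ in absolute value. If such an arc meets $\Gamma$ at a point $\theta'$, then $\|\Psi_{\theta} - \Psi_{\theta'}\|_{\infty} \leq n^{O(1)}L^{-g}$ on the whole arc, by \eqref{psiLip}. A change of variables and \eqref{psiL1} for $\theta'$ now give \eqref{onePair}.

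The vectors $y_{v,v'}$ have the same lengths as the vectors $L^{g}(y - y')$ with $y,y' \in Y_{j - g}$. So $L^{g - j}\sum |y_{v,v'}|^{-1} \lesssim nL^{-g}$ by \eqref{sums}. Thus the part of \eqref{splitCross} with $|y_{v,v'}| \geq L^{4g}$ has integral at most $n^{O(1)}L^{-\eta g/2}$ over $\{\theta : \theta_{j} \in \Gamma\}$.

\emph{Nearby pairs.} Suppose that $|y_{v,v'}| < L^{4g}$, and that the longest common prefix of $v$ and $v'$ has length $l < j - R$. Put $m := j - l - 4g > R - 4g$. The $m$ letters of $v$ and $v'$ following the common prefix form a pair as in Lemma \ref{aux}(i), and each word has $3g$ further letters. So the number of nearby pairs is
\begin{displaymath} \lesssim \sum_{m > R - 4g} L^{j - 4g - m}L^{(1 - a)m}L^{6g} \lesssim L^{j + 6g - aR}. \end{displaymath}
By \eqref{psiSize}, these pairs contribute at most $n^{O(1)}L^{8g - aR} \leq n^{O(1)}L^{-g}$ to \eqref{splitCross}.

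We have shown that $\calX_{j}$ has integral at most $n^{O(1)}L^{-\eta g/2}$ outside a set of measure $\lesssim n^{4}L^{-\eta g}$. By choosing $C_{0}$ large, we can make $L^{\eta g}$ exceed any fixed power of $n$. The lemma follows by summing over $j$ and applying Chebyshev's inequality. \end{proof}

\subsection{Crowded words}\label{s:crowded}

Fix $\theta \in S^{1}$ and $M \geq 1$. A word $w \in D^{j}$ is \emph{crowded} if
\begin{displaymath} \#\{v \in D^{j} : |x_{v} - x_{w}| \leq L^{-j}\} > M. \end{displaymath}
It is \emph{free} if none of its prefixes, including $w$ itself, is crowded. Let $\calF_{j} \subset D^{j}$ be the set of free words, and let $\alpha_{j} := L^{-j}\# \calF_{j}$. The sequence $\alpha_{j}$ is non-increasing, with $\alpha_{0} = 1$. The \emph{parent} of a word is obtained by deleting its last letter.

An interval of length $L^{-j}$ contains $x_{w}$ for at most $M$ words $w \in \calF_{j}$. Consequently,
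\begin{equation}\label{packing} \#\{w \in D^{j} : w \text{ has a free parent and } x_{w} \in I\} \lesssim M \quad \text{whenever } |I| \leq L^{-j}, \end{equation}
where $I$ is an interval.

Crowded words cast a small shadow. Indeed, if $u$ is crowded, then the interval $I_{u} := [x_{u} - 3L^{-|u|},x_{u} + 3L^{-|u|}]$ has measure at least $M|I_{u}|/6$ for the projection of $\mu$. If $w \in D^{n}$ extends $u$, then $\pi_{\theta}(B(z_{w},2L^{-n})) \subset I_{u}$. The discs $B(z_{w},2L^{-n})$ cover $K(L^{-n})$, and any finite family of intervals has a subfamily with the same union and overlap at most two. Therefore
\begin{equation}\label{shadow} |\pi_{\theta}(K(L^{-n}))| \leq \frac{12}{M} + 4\alpha_{n}. \end{equation}
The next lemma will force $\alpha_{j}$ to decay.

\begin{lemma}\label{master} There is a constant $C_{2}$ such that the following holds. Let $0 \leq j_{0} < j_{1} \leq n$ be multiples of $R$, and let $\calJ := R\Z \cap (j_{0},j_{1}]$. Then
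\begin{displaymath} \sum_{j \in \calJ \, : \, \theta_{j} \notin E} \alpha_{j} \leq R^{C_{2}}\Big( MN\alpha_{j_{0}} + \sum_{j \in \calJ} \calX_{j}(\theta) \Big). \end{displaymath}
\end{lemma}

\begin{proof} We estimate the numbers $\|\calF_{j}\|_{j}^{2}$ from below and from above.

\emph{The lower bound.} Let $j \in \calJ$ with $\theta_{j} \notin E$. Let $\calF_{j}' \subset D^{j}$ be the set of all extensions of words in $\calF_{j - R}$. By \eqref{cylinder} and \eqref{diagonal}, each $u \in D^{j - R}$ satisfies $\|[u]\|_{j}^{2} \gtrsim L^{R - j}R^{-C_{1} - 1}$. Hence
\begin{equation}\label{fullEnergy} R^{-C_{1} - 1}\alpha_{j - R} \lesssim \|\calF_{j}'\|_{j}^{2} + \calX_{j}(\theta). \end{equation}
The set $\calF_{j}' \setminus \calF_{j}$ is the disjoint union of the sets $\calB_{s}$, $j - R < s \leq j$, where $\calB_{s}$ consists of the extensions of the crowded words $u \in D^{s}$ with a free parent. There are $L^{s}(\alpha_{s - 1} - \alpha_{s})$ such words $u$.

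Partition $\R$ into intervals $I$ of length $L^{-j}/N$, and let $n_{u}(I)$ be the number of $w \in [u]$ with $x_{w} \in I$. By \eqref{packing}, for each $I$ only $\lesssim M$ of the words $u$ have $n_{u}(I) > 0$. Since $Y_{R}$ is a disjoint union of $L^{R - (j - s)}$ translates of $Y_{j - s}$, the bound \eqref{coincidences} for $\theta_{j}$ implies that $\sum_{I} n_{u}(I)^{2} \leq 2L^{j - s}$ for each $u$. So, by \eqref{filter}, \eqref{meanValue}, and Cauchy--Schwarz,
\begin{displaymath} \|\calB_{s}\|_{j}^{2} \lesssim \epsilon NR^{3}L^{-j}\sum_{I} \Big( \sum_{u} n_{u}(I) \Big)^{2} \lesssim R^{3}M(\alpha_{s - 1} - \alpha_{s}). \end{displaymath}
Summing over $s$ gives $\|\calF_{j}' \setminus \calF_{j}\|_{j}^{2} \lesssim R^{4}M(\alpha_{j - R} - \alpha_{j})$. With \eqref{fullEnergy}, we arrive at
\begin{equation}\label{lower} R^{-C_{1} - 1}\alpha_{j} \lesssim \|\calF_{j}\|_{j}^{2} + \calX_{j}(\theta) + R^{4}M(\alpha_{j - R} - \alpha_{j}). \end{equation}
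The last terms sum over $j \in \calJ$ to at most $R^{4}M\alpha_{j_{0}}$. So the lemma will follow from
\begin{equation}\label{upper} \sum_{j \in \calJ} \|\calF_{j}\|_{j}^{2} \leq R^{O(1)}MN\alpha_{j_{0}}. \end{equation}

\emph{The frozen function.} Let $\calS$ be the set of words $w$ with $j_{0} < |w| \leq j_{1} + 1$ which have a free parent, and which are either crowded or have length $j_{1} + 1$. No word in $\calS$ extends another one, and for $j_{0} \leq j \leq j_{1}$,
\begin{equation}\label{decomposition} \sum_{w \in \calF_{j}} \mu_{w} = \sum_{w \in \calS \, : \, |w| > j} \mu_{w}. \end{equation}
In particular, $\sum_{w \in \calS} L^{-|w|} = \alpha_{j_{0}}$. Fix a real even Schwartz function $\varphi$ with $\hat{\varphi}(0) = 1$ and $\hat{\varphi}$ supported in $[-1,1]$. Put
\begin{displaymath} f := \sum_{w \in \calS} f_{w}, \qquad f_{w}(x) := \varphi(L^{|w|}(x - x_{w})). \end{displaymath}
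If $|v| \geq |w| = s$, then $|\int f_{w}f_{v}| \lesssim L^{-|v|}(1 + L^{s}|x_{w} - x_{v}|)^{-2}$. Fix $w \in \calS$, and group the words $v \in \calS$ with $|v| \geq s$ according to their prefix $u$ of length $s$. Each such $u$ has a free parent, the numbers $L^{-|v|}$ in its group sum to at most $L^{-s}$, and $|x_{v} - x_{u}| \leq L^{-s}$. So \eqref{packing} gives $\sum_{v} |\int f_{w}f_{v}| \lesssim ML^{-|w|}$. Summing over $w$,
\begin{equation}\label{frozen} \|f\|_{2}^{2} \lesssim M\alpha_{j_{0}}. \end{equation}

\emph{The test functions.} For $j \in \calJ$, let
\begin{displaymath} h_{j}(x) := \sum_{w \in \calF_{j}} \kappa_{\theta_{j}}(L^{j}(x - x_{w})). \end{displaymath}
Let $\nu_{w}$ be the image of $\mu_{w}$ under $\pi_{\theta}$, and let $\nu^{j} := \sum_{w \in \calF_{j}} \nu_{w}$. Then
\begin{displaymath} \widehat{h_{j}}(L^{j}t) = L^{-j}\widehat{\kappa_{\theta_{j}}}(t)S_{\calF_{j}}(t) \quad \text{and} \quad \widehat{\nu^{j}}(L^{j}t) = L^{-j}\hat{\mu}(t\theta_{j})S_{\calF_{j}}(t). \end{displaymath}
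By Parseval's formula and \eqref{filter},
\begin{equation}\label{parseval} \int h_{j} \, d\nu^{j} = \|\calF_{j}\|_{j}^{2} \quad \text{and} \quad \|h_{j}\|_{2}^{2} \leq \epsilon^{-1}\|\calF_{j}\|_{j}^{2}. \end{equation}
The support of $\widehat{h_{j}}$ lies in $\{L^{j} < |r| \leq L^{j + R}\}$. So the functions $h_{j}$, $j \in \calJ$, are orthogonal, and $\int h_{j}f_{w} = 0$ whenever $|w| \leq j$. By \eqref{decay}, the packing of free words, and Bernstein's inequality,
\begin{displaymath} \|h_{j}\|_{\infty} \leq R^{O(1)}MN \quad \text{and} \quad \|h_{j}'\|_{\infty} \lesssim L^{j + R}\|h_{j}\|_{\infty}. \end{displaymath}
Both $f_{w} \, dx$ and $\nu_{w}$ have total mass $L^{-|w|}$. Comparing each of them with the same point mass at $x_{w}$, we get
\begin{displaymath} \Big| \int h_{j}f_{w} \, dx - \int h_{j} \, d\nu_{w} \Big| \leq R^{O(1)}MN \cdot L^{-|w|}\min\{1,L^{j + R - |w|}\}. \end{displaymath}
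For fixed $w$, the minima sum to $O(1)$ over $j \in \calJ$ with $j < |w|$. So \eqref{decomposition} and \eqref{parseval} imply that the left hand side $\Sigma$ of \eqref{upper} satisfies
\begin{displaymath} \Sigma \leq \int f\sum_{j \in \calJ} h_{j} \, dx + R^{O(1)}MN\alpha_{j_{0}} \leq \|f\|_{2}(\Sigma/\epsilon)^{1/2} + R^{O(1)}MN\alpha_{j_{0}}. \end{displaymath}
Now \eqref{upper} follows from \eqref{frozen} and $1/\epsilon = R^{C_{1}}N$. \end{proof}

\subsection{Conclusion of the proof}

Write $F_{n}(\theta) := |\pi_{\theta}(K(L^{-n}))| \leq 4$. We claim that, for some constant $C_{3}$ and all large $n$,
\begin{equation}\label{weakType} \sigma\Big\{ \theta : F_{n}(\theta) > \frac{R^{C_{3}}N}{n} \Big\} \leq \frac{R^{C_{3}}}{N} \end{equation}
whenever $N \geq 1$ is a power of $L$. This is trivial if $N < R^{C_{1}}$ or $N > n$, so we may assume that $N$ is as in Section \ref{s:cross}. Put
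\begin{displaymath} J := \lfloor n/R^{2} \rfloor \quad \text{and} \quad M := \frac{J}{4R^{C_{2}}N}. \end{displaymath}
We may assume that $M \geq 1$, since otherwise \eqref{weakType} is again trivial. Consider the sets
\begin{displaymath} \calJ_{l} := R\Z \cap (lJR,(l + 1)JR], \qquad 0 \leq l < R. \end{displaymath}
Each has $J$ elements, and all of them lie in $[R,n]$. The maps $\theta \mapsto \theta_{j}$ preserve $\sigma$. So, for each $l$, the directions for which $\theta_{j} \in E$ for more than half of the indices $j \in \calJ_{l}$ have measure at most $2\sigma(E)$. Discard these directions for all $l$, as well as the exceptional set of Lemma \ref{cross}. The discarded set has measure at most $3R^{C_{1} + 1}/N$.

For the remaining directions, Lemma \ref{master} gives
\begin{displaymath} \tfrac{1}{2}J\alpha_{(l + 1)JR} \leq R^{C_{2}}(MN\alpha_{lJR} + 1), \quad \text{that is,} \quad \alpha_{(l + 1)JR} \leq \frac{\alpha_{lJR}}{2} + \frac{1}{2MN}. \end{displaymath}
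After $R$ iterations, $\alpha_{n} \leq 2^{-R} + 1/M \leq 2/M$. By \eqref{shadow}, we get $F_{n}(\theta) \leq 20/M$, and this proves \eqref{weakType}. Summing \eqref{weakType} over the $\lesssim R$ powers $N \leq n$, we find that
\begin{displaymath} \Fav(K(L^{-n})) = \int F_{n} \, d\sigma \lesssim \frac{R^{2C_{3} + 1}}{n}. \end{displaymath}
Since $R \lesssim \log n$, this is the upper bound in \eqref{mainBound}.

For completeness, here is the standard proof of the lower bound. The function
\begin{displaymath} \sum_{w \in D^{n + 1}} \mathbf{1}_{[x_{w} - L^{-n - 1}, \, x_{w} + L^{-n - 1}]} \end{displaymath}
has integral $2$, and is supported in $\pi_{\theta}(K(L^{-n}))$. By \eqref{sums}, the square of its $L^{2}$-norm has $\sigma$-mean $\lesssim n$. So Cauchy--Schwarz gives $\int F_{n}^{-1} \, d\sigma \lesssim n$, and hence $\int F_{n} \, d\sigma \gtrsim 1/n$.

Finally, apply Chebyshev's inequality and the Borel--Cantelli lemma to the bounds for $\int F_{n} \, d\sigma$ and $\int F_{n}^{-1} \, d\sigma$ along the sequence $n = 2^{m}$. Since $F_{n}(\theta)$ is non-increasing in $n$, it follows that almost every $\theta$ satisfies
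\begin{displaymath} \frac{1}{n(\log n)^{3}} \leq F_{n}(\theta) \leq \frac{(\log n)^{C + 3}}{n} \end{displaymath}
for all large $n$. The proof of Theorem \ref{main} is complete.

\appendix

\section{Three estimates for self-similar sets}\label{s:appendix}

This appendix contains the proof of Lemma \ref{aux}.

\begin{proof}[Proof of (i)] By a theorem of Schief \cite{Sc}, the set $U$ in the open set condition can be chosen to meet $K$. Write $T_{w} := T_{w_{1}} \circ \cdots \circ T_{w_{j}}$. Then there is a word $u$ such that $T_{u}(K)$ is a compact subset of $U$. Note also that $K \subset \overline{U}$.

Suppose that $w \in D^{j}$ contains a copy of $u$ right after its first $l \geq 1$ letters. Then $T_{w}(K)$ lies at distance $\gtrsim L^{-l}$ from the complement of $T_{w_{1}}(U)$, and hence from $T_{w'}(K)$ whenever $w_{1}' \neq w_{1}$. If moreover $|z_{w} - z_{w'}| \leq 3L^{-j}$, this forces $l \geq j - O(1)$. So, for each pair counted in (i), the word $w$ contains no copy of $u$ starting at the positions $2,\ldots,j - O(1)$. There are $\lesssim L^{j}(1 - L^{-|u|})^{j/|u|}$ such words $w$. Each belongs to $\lesssim 1$ pairs, by the separation of $Y_{j}$. \end{proof}

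Both (ii) and (iii) rely on the following bound for large values. The proof is a version of the Erd\H{o}s--Kahane argument, see \cite{PSS}. This is the only place where the non-collinearity of $D$ is used.

\begin{lemma}\label{largeValues} There is $\eta \in (0,\tfrac{1}{4}]$ such that, for every $g \geq 0$ and every disc $B$ of radius $1$, the set $\{\xi \in B : |H_{g}(\xi)| \geq L^{-\eta g}\}$ can be covered by $\lesssim L^{g/2}$ discs of radius $L^{-g}$. \end{lemma}

\begin{proof} Pick non-collinear $d_{0},d_{1},d_{2} \in D$, and let $\Omega$ be the lattice of those $\xi$ for which $(d_{1} - d_{0}) \cdot \xi$ and $(d_{2} - d_{0}) \cdot \xi$ are integers. Choose $\delta \in (0,1/L)$ so small that distinct points of $\Omega$ are more than $2(L + 1)\delta$ apart. There is $c_{1} < 1$ such that $|P_{0}(\xi)| \leq c_{1}$ whenever $\dist(\xi,\Omega) > \delta$. Since $P_{k}(\xi) = P_{0}((A^{T})^{k}\xi)$, the inequality $|H_{g}(\xi)| \geq L^{-\eta g}$ implies that the set
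\begin{displaymath} Z(\xi) := \{k \in \Z \cap (-g,0] : \dist((A^{T})^{k}\xi,\Omega) > \delta\} \end{displaymath}
has at most $\eta' g$ elements, where $\eta' := \eta \log L/\log(1/c_{1})$.

Fix a set $Z$ of at most $\eta' g$ indices. We cover $\{\xi \in B : Z(\xi) = Z\}$, starting with $O(1)$ discs of radius $\delta L$. For $k = 0,-1,\ldots,1 - g$ in turn, we replace each disc of radius $\delta L^{k + 1}$ by discs of radius $\delta L^{k}$. If $k \in Z$, then $C_{4} \lesssim L^{2}$ new discs suffice. If $k \notin Z$, then one suffices: the image of the old disc under $(A^{T})^{k}$ has radius $\delta L$, so it comes within distance $\delta$ of at most one point of $\Omega$. Summing over $Z$, we need
\begin{displaymath} \lesssim C_{4}^{\eta' g}\sum_{l \leq \eta' g} \binom{g}{l} \end{displaymath}
discs of radius at most $L^{-g}$. This number is $\lesssim L^{g/2}$ if $\eta$ is small enough. \end{proof}

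\begin{proof}[Proof of (ii)] By \eqref{meanValue} and the separation of $Y_{j}$, we have $\int_{B} |H_{j}|^{2} \lesssim L^{-j}$. By Lemma \ref{largeValues}, the set where $|H_{j}| \geq L^{-\eta j}$ has area $\lesssim L^{-3j/2}$ in $B$. Hence $\int_{B} |H_{j}|^{4} \lesssim L^{-(1 + 2\eta)j} + L^{-3j/2}$, and the first term dominates. \end{proof}

\begin{proof}[Proof of (iii)] Write $m(F) := \int_{F} L^{j}|H_{j}|^{2}$. For $0 \leq g \leq j$, we have $H_{j}(\xi) = H_{g}(\xi)H_{j - g}((A^{T})^{-g}\xi)$. The second factor is an exponential sum with $aL^{g}$-separated frequencies. So, by \eqref{meanValue}, every square $q$ of side-length $L^{-g}$ satisfies
\begin{displaymath} m(q) \lesssim L^{g}|q|\sup_{q} |H_{g}|^{2}. \end{displaymath}
The case $g = 0$ gives $m(B) \lesssim |B|$. Next, let $F \subset B$ and $L^{-j} \leq s \leq 1$, and choose $g$ with $L^{-g} \leq s < L^{1 - g}$. Cover $F$ by grid squares of side-length $L^{-g}$. By Lemma \ref{largeValues}, we have $|H_{g}| < L^{-\eta g}$ on all but $\lesssim L^{g/2}|B|$ of them. Therefore
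\begin{equation}\label{nonConc} m(F) \lesssim s^{2\eta - 1}|F(2s)| + s^{1/2}|B|, \end{equation}
where $F(2s)$ is the $2s$-neighbourhood of $F$.

It remains to understand the sublevel sets of $P_{0}$. Choose a unit vector $v$ for which the numbers $d \cdot v$, $d \in D$, are distinct, and let $\partial$ denote differentiation in the direction $v$. Since Vandermonde matrices are invertible, there is $c_{2} > 0$ such that
\begin{displaymath} \max_{0 \leq l \leq L - 1} |\partial^{l}P_{0}(\xi)| \geq c_{2}, \qquad \xi \in \R^{2}. \end{displaymath}
Put $\gamma := \eta/2$ and $\lambda_{l} := \lambda^{\gamma^{l}}$. As $m(B) \lesssim |B|$, we may assume that $\lambda$ is small. In particular $\lambda_{L - 1} < c_{2}$, and $\lambda_{l}$ is much smaller than $\lambda_{l + 1}$. Then $\{|P_{0}| \leq \lambda\}$ is covered by the sets
\begin{displaymath} V_{l} := \{|\partial^{l}P_{0}| \leq \lambda_{l} \text{ and } |\partial^{l + 1}P_{0}| > \lambda_{l + 1}\}, \qquad 0 \leq l \leq L - 2. \end{displaymath}
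On $V_{l}(2\lambda_{l})$ we have $|\partial^{l}P_{0}| \lesssim \lambda_{l}$ and $|\partial^{l + 1}P_{0}| \geq \lambda_{l + 1}/2$. Consider a segment parallel to $v$ which meets this set, and whose length is a small constant times $\lambda_{l + 1}$. Along it, $\partial^{l + 1}P_{0}$ stays within $\lambda_{l + 1}/4$ of a fixed number of modulus at least $\lambda_{l + 1}/2$. So the segment meets $V_{l}(2\lambda_{l})$ in a set of diameter $\lesssim \lambda_{l}/\lambda_{l + 1}$. It follows that $V_{l}(2\lambda_{l})$ has area $\lesssim \lambda_{l}/\lambda_{l + 1}^{2}$ in every disc of radius $3$.

Finally, let $F_{l} := \{\xi \in B : (A^{T})^{k}\xi \in V_{l}\}$. These sets cover $B \cap \{|P_{k}| \leq \lambda\}$. The map $(A^{T})^{k}$ is a contraction which sends $B$ onto a unit disc, so $|F_{l}(2\lambda_{l})| \lesssim \lambda_{l}\lambda_{l + 1}^{-2}|B|$. By \eqref{nonConc} with $s = \lambda_{l}$,
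\begin{displaymath} m(F_{l}) \lesssim \big(\lambda_{l}^{2\eta}\lambda_{l + 1}^{-2} + \lambda_{l}^{1/2}\big)|B| \lesssim \lambda_{l + 1}|B|. \end{displaymath}
This proves (iii) with $c := \gamma^{L - 1}$. \end{proof}

\end{document}
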